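\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amsthm,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theo}{Theorem}
\newtheorem*{theo*}{Theorem}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ba}{\mathbb{B}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bx}{\boldsymbol{\xi}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sM}{\mathsf{M}}
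\newcommand{\sS}{\mathsf{S}}

\begin{document}

\title{Free analytic calculus and Brown measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the empirical eigenvalue distribution of $F(X_1,X_2,\ldots)$ converges to the Brown measure of its free limit for every real-analytic non-commutative function $F$ of finitely or countably many variables. The matrices $X_j$ may be independent GUE matrices, or may come from a Gibbs ensemble or from the Brownian motion on $GL_N(\C)$. The theorem extends the recent results on polynomials, and it applies to matrix diffusions with analytic drift and arbitrarily degenerate additive noise. We also prove that analyticity cannot be replaced by smoothness: there is a $C^\infty$ non-commutative function which is nilpotent on all self-adjoint matrices, and whose value at a free semicircular family has a non-trivial Brown measure.
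\end{abstract}

\tableofcontents

\section*{Introduction}

\subsection*{Eigenvalues and Brown measure}

Let $(\mathcal A,\tau)$ be a tracial $W^*$-probability space. The Brown measure~\cite{Brown} of $a\in\mathcal A$ is the probability measure $\mu_a$ on $\C$ such that
$$\int\log|z-\lambda|\diff\mu_a(\lambda)=\tau\left(\log|a-z|\right)\qquad\text{for all }z\in\C.$$
For a matrix, it is the empirical distribution of the eigenvalues. We say that random tuples $X^{(N)}$ of self-adjoint $N\times N$ matrices converge in distribution to a self-adjoint tuple $x$ of $\mathcal A$ if $\frac1N\Tr P(X^{(N)})\to\tau(P(x))$ in probability for every polynomial $P$. This does not determine the eigenvalues of non-normal matrices. For example, the nilpotent Jordan block converges in $*$-distribution to a Haar unitary.

In~\cite{Cebron}, C\'ebron extended the polynomial calculus in order to prove that the Brownian motion $G_t^{(N)}$ on $GL_N(\C)$ converges in $*$-distribution to the free multiplicative Brownian motion $G_t$ of Biane~\cite{Biane}; see also Kemp~\cite{Kemp}. The convergence of the eigenvalues of $G_t^{(N)}$ to $\mu_{G_t}$ was obtained twelve years later by Brailovskaya, Cook, Kemp and Parraud~\cite{BCKP}. For polynomials in Gaussian matrices, the corresponding conjecture of~\cite{BSS} was proved for Ginibre matrices without adjoints by Cook, Guionnet and Husson in degree two~\cite{CGH} and by Han in all degrees~\cite{Han1}, and then in the following form.

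\begin{theo*}[Collins, Kitagawa, Miyagawa, Yuan, Zhong~\cite{CKMYZ}]
Let $X^{(N)}$ be a tuple of independent GUE matrices and $s$ a free semicircular family. For every polynomial $P$, $\mu_{P(X^{(N)})}$ converges weakly to $\mu_{P(s)}$ almost surely.
\end{theo*}

Han~\cite{Han2} then treated Wigner matrices with bounded densities. These proofs start by replacing $P$ with a linear pencil of finite size. They do not reach a function such as $e^{X_1X_2}+X_1$ or $(1+X_1^2+X_2^2)^{1/2}+iX_1$, or the solution of a nonlinear differential equation driven by random matrices. Polynomial approximation does not close the gap, because a perturbation of norm $e^{-cN}$ can move all the eigenvalues.

We ask for which functions the Brown measure describes the eigenvalues. We show that it does for all analytic functions, and that it does not for all smooth ones.

\subsection*{Analytic functions}

Let $\Ba_R$ be the set of tuples of self-adjoint matrices, of all sizes, with norms at most $R$. We call $F$ \emph{analytic on $\Ba_R$} if it extends to a bounded non-commutative function on a complex neighbourhood of $\Ba_R$, however thin, whose width does not depend on the size (Definition~\ref{analytic}). We call it \emph{analytic} if this holds for all $R$. No convergence of the Taylor series on $\Ba_R$ is required. The two functions above are analytic.

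On the random matrices, we assume that a small perturbation $\xi$ typically lowers the logarithm of the density by at most $O(1+N\Tr|\xi|)$. We call such a sequence \emph{regular} (Definition~\ref{regular}). Independent GUE matrices are regular, and so are all polynomial Gibbs ensembles with tight norms. Neither independence nor unitary invariance is assumed.

\begin{theo}\label{main}
Let $X^{(N)}$ be a regular sequence of finite or countable tuples which converges in distribution to $x$, with $\Pb(X^{(N)}\in\Ba_R)\to1$. For every $F$ analytic on $\Ba_R$,
$$\mu_{F(X^{(N)})}\longrightarrow\mu_{F(x)}\qquad\text{weakly, in probability.}$$
\end{theo}

Theorem~\ref{main} follows from an estimate on small singular values which holds at all scales. For an operator $T$, we denote by $\nu(T,t)$ the rank of $\mathbf 1_{[0,t]}(|T|)$. For a matrix, it is the number of singular values in $[0,t]$.

\begin{theo}\label{wegner}
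Let $f$ be analytic on $\Ba_R$ with values in $M_n(\C)$, and let $f(0)$ be invertible. There exists $\alpha>0$ with the following property. For every regular sequence such that $\Pb(X^{(N)}\in\Ba_R)\to1$ and every $\kappa>0$, there exist $C>0$ and events $\mathcal E_N\subset\{X^{(N)}\in\Ba_R\}$ with $\liminf_N\Pb(\mathcal E_N)\geq1-\kappa$, such that
$$\E\left[\mathbf 1_{\mathcal E_N}\,\nu\big(f(X^{(N)}),t\big)^2\right]\leq CN^2t^\alpha\qquad\text{for all $N$ and all }t>0.$$
\end{theo}

In particular, the least singular value of $f(X^{(N)})$ is at least $N^{-3/\alpha}$ with probability tending to one.

\subsection*{Brownian motions}

Since countably many variables are allowed, Theorem~\ref{main} applies to functionals of a whole Brownian path. Let $W$ be a $d$-tuple of independent self-adjoint Brownian motions of size $N$, with GUE law at time $1$. Consider the equation on self-adjoint $n$-tuples
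\begin{equation}\label{sde}
Y_t=y_0+\int_0^tb(Y_s)\diff s+\sigma W_t,\qquad 0\leq t\leq T.
\end{equation}
Here $y_0\in\mathbb R^n$, the drift $b$ is analytic and preserves self-adjointness, and $\sigma$ is any real $n\times d$ matrix. We call the equation \emph{non-explosive} if, when $W$ is replaced by any continuous self-adjoint path, the solution exists on $[0,T]$ and is bounded in terms of the supremum norm of the path only.

\begin{theo}\label{brownian}
The empirical eigenvalue distribution of each of the following matrices converges weakly, in probability, to the Brown measure of its free counterpart:
\begin{enumerate}
\item any analytic function of the real and imaginary parts of $G^{(N)}_{t_1},\ldots,G^{(N)}_{t_k}$, and any polynomial in $G^{(N)}_{t_1},\ldots,G^{(N)}_{t_k}$, their adjoints, and the inverses of both;
\item any analytic function of $Y_{t_1},\ldots,Y_{t_k}$, where $Y$ solves a non-explosive equation~\eqref{sde}.
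\end{enumerate}
\end{theo}

The first item contains all the polynomials whose traces were considered in~\cite{Cebron}. The second needs no ellipticity and no bracket condition. It covers every analytic drift of linear growth, and the time-ordered exponentials $\dot V_t=P(W_t)V_t$ for every polynomial $P$.

\subsection*{Smooth functions}

Call $F$ \emph{smooth} if it is a limit of polynomials, together with all its derivatives, in operator norm and uniformly on each $\Ba_R$. By uniform approximation, a smooth function of GUE matrices converges to its free limit in $*$-distribution and in norm. Its eigenvalues need not follow.

\begin{theo}\label{smooth}
There exists a smooth function $F$ of three variables such that $F(X)$ is nilpotent for every triple $X$ of self-adjoint matrices of any size, whereas for a free semicircular triple $s$,
$$\mu_{F(s)}\big(\{|z|\geq1\}\big)\geq1/4.$$
\end{theo}

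\subsection*{Method and earlier work}

In Section~\ref{calculus}, the realization theorem of Agler and McCarthy~\cite{AM} turns an analytic function into a pencil of infinite size, which is a strict contraction up to a term of finite rank. A maximal chain of invariant subspaces, as in Ringrose~\cite{Ringrose}, leaves finitely many irreducible blocks which matter.

In Section~\ref{small}, we show that an almost null vector of an irreducible block must spread over the whole coefficient space, since it would otherwise solve an overdetermined system. The small singular values then react to the noise at first order, and a change of variables bounds their number. Section~\ref{matrices} contains the proofs of Theorems~\ref{main} and~\ref{brownian}, and Section~\ref{counter} that of Theorem~\ref{smooth}.

For finite pencils, the reduction to irreducible blocks and the use of a covering argument with a surplus of equations are due to Han~\cite{Han1,Han2}; see also~\cite{MSY} for the role of such subspaces in the free limit. Here the blocks may have infinite dimension and the determinant has no finite degree, so that neither finite-dimensional algebra nor polynomial anti-concentration is available. Our change of variables is a finite-$N$ relative of the use of conjugate variables in~\cite{BM,CS}. The function of Theorem~\ref{smooth} is modelled on Kakutani's weighted shift, a norm limit of nilpotent operators with positive spectral radius (see~\cite{Halmos}).

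Our constants come from compactness, and we obtain convergence in probability only. We do not treat degenerate equations with multiplicative It\^o noise.

\section{The analytic calculus}\label{calculus}

This section is deterministic. We define analytic functions, and we reduce the study of their small singular values to finitely many irreducible pieces.

\subsection{Definition}

The index set $J$ is $\{1,\ldots,d\}$ or $\{1,2,\ldots\}$. For $X\in M_N(\C)^J$, set
$$\|X\|=\sup_j\|X_j\|,\qquad\|X\|_1=\sum_j\Tr|X_j|,\qquad\|X\|_2^2=\sum_j\Tr(X_j^*X_j).$$
The real vector space of self-adjoint $N\times N$ matrices is denoted by $\He_N$. The letters $C,c$ denote positive constants which never depend on $N$.

\begin{definition}\label{analytic}
A function $f$ is analytic on $\Ba_R$, with values in $M_n(\C)$, if for some $\varepsilon>0$ it assigns an element $f(X)\in M_n(\C)\otimes M_N(\C)$ to every $N$ and every $X\in M_N(\C)^J$ in the tube
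$$\|\operatorname{Re}X\|<R+\varepsilon,\qquad\|\operatorname{Im}X\|<\varepsilon,$$
in such a way that:
\begin{enumerate}
\item $\|f(X)\|$ is bounded independently of $N$ and $X$;
\item if $SX_j=X'_jS$ for all $j$, where $S$ is a rectangular matrix, then $(1\otimes S)f(X)=f(X')(1\otimes S)$;
\item for each $N$, $f$ is continuous for coordinatewise convergence.
\end{enumerate}
Unless $n$ is mentioned, we take $n=1$.
\end{definition}

When $J$ is finite, the first two conditions imply that $f$ is holomorphic~\cite{KVV}. By the Cauchy estimate, it is then Lipschitz on any thinner tube, uniformly in $N$. We write $f(0)\in M_n(\C)$ for the value at the zero tuple of size one.

\subsection{Realization}

Let $(P_j)_{j\in J}$ be mutually orthogonal projections on a Hilbert space $\K$. To a tuple $Z$ of size $N$ we associate the operator
$$\bZ=\sum_jP_j\otimes Z_j\quad\text{on }\K\otimes\C^N,$$
so that $\|\bZ\|\leq\|Z\|$. In the same way, $\bx$ is associated to a tuple $\xi$. We omit the factor $\otimes\,1_{\C^N}$ from constant operators.

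\begin{theo*}[{Agler, McCarthy~\cite[Section 8]{AM}}]
Let $J$ be finite, and let $h$ satisfy conditions \textup{(1)} and \textup{(2)} on the polydisc $\{\|Z\|<1\}$. There exist $\K$ and $(P_j)$ as above, a contraction $\sD$ on $\K$, and bounded operators $\sB:\K\to\C^n$ and $\sC:\C^n\to\K$ such that
$$h(Z)=h(0)+\sB\bZ(1-\sD\bZ)^{-1}\sC\qquad\text{whenever }\|Z\|<1.$$
\end{theo*}

The statement remains true for infinite $J$ under condition~(3). Indeed, the norms of $\sB$ and $\sC$ are bounded in terms of $\sup\|h\|$ only. We can therefore take an ultraproduct of the realizations of $h(Z_1,\ldots,Z_d,0,\ldots)$ as $d\to\infty$. This gives the formula for finitely supported $Z$. For general $Z$, the truncations of $\bZ$ converge strongly, and both sides pass to the limit.

Let $f$ be as in Definition~\ref{analytic}. Set
$$\psi(z)=\varepsilon\operatorname{artanh}(r_0z),\qquad\text{where $r_0\in(0,1)$ is such that }\psi(1)=R+\varepsilon/2.$$
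On the closed unit disc, $|\psi|\leq R+\varepsilon/2$ and $|\operatorname{Im}\psi|\leq\pi\varepsilon/4$. By unitary dilation, the same bounds hold for $\psi$ of a contraction. Thus $\psi$, applied to each coordinate, maps the polydisc into the tube, and the theorem applies to $f\circ\psi$.

Set $\theta=\psi^{-1}(R)<1$. For $X\in\Ba_R$, the tuple $Z=\psi^{-1}(X)$ belongs to $\Ba_\theta$, and
\begin{equation}\label{real}
f(X)=f(0)+\sB\bZ(1-\sD\bZ)^{-1}\sC.
\end{equation}
From now on, $Z$ always denotes an element of $\Ba_\theta$.

\subsection{Tight sets}

For $v=\sum_av_a\otimes e_a\in\K\otimes\C^N$, where $(e_a)$ is the canonical basis, set
$$\omega(v)=\sum_av_av_a^*.$$
This is the partial trace of $vv^*$, a positive trace-class operator on $\K$. We have $\|\omega(v)-\omega(v')\|_1\leq(\|v\|+\|v'\|)\|v-v'\|$.

A subset of $\bigcup_N\K\otimes\C^N$ is called \emph{tight} if it is bounded and if, for all $\eta>0$, there is a projection $Q$ of finite rank on $\K$ such that $\|v-Qv\|\leq\eta$ on the whole subset. The image of a tight set by $\omega$ is relatively compact for the trace norm.

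\begin{lemma}\label{tight}
Let $\mathsf T$ be a contraction on $\K$ and $\mathsf L:\C^k\to\K$ be linear. The vectors $(1-\mathsf T\bZ)^{-1}\mathsf Ly$, with $Z\in\Ba_\theta$ and $\|y\|\leq1$, form a tight set.
\end{lemma}

\begin{proof}
Tightness is preserved by sums, by uniform limits, and by fixed bounded operators on $\K$. If $Q$ has finite rank, then $\|\sum_{j>m}P_jQ\|\to0$ as $m\to\infty$. On a tight set, $\bZ v$ is therefore the uniform limit of $\sum_{j\leq m}(P_j\otimes Z_j)v$. Hence multiplication by the operators $\bZ$ preserves tightness, and we conclude with the Neumann series.
\end{proof}

The same truncations in~\eqref{real}, followed by a polynomial approximation of $\psi^{-1}$ on $[-R,R]$, show that $f$ is a uniform limit of polynomials on $\Ba_R$. If $x$ is a limit in distribution of tuples of $\Ba_R$, then $\|P(x)\|\leq\sup_{\Ba_R}\|P\|$ for all polynomials $P$. This defines $f(x)$.

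Define
$$\langle\omega',\omega\rangle_m=\sum_{j\leq m}\Tr(\omega'P_j\omega P_j).$$
If $\xi$ runs over an orthonormal basis of $(\He_N^m,\|\cdot\|_2)$, then for all $p,v\in\K\otimes\C^N$,
\begin{equation}\label{pairing}
\sum_\xi|\langle p,\bx v\rangle|^2=\langle\omega(p),\omega(v)\rangle_m.
\end{equation}
Indeed, such a basis is a complex orthonormal basis of $M_N(\C)^m$, so it can be replaced by matrix units. Both sides then equal $\sum_{j\leq m}\sum_{a,b}|\langle p_b,P_jv_a\rangle|^2$.

For a closed subspace $E\subset\K$, we denote by $\Pi_E$ the orthogonal projection onto $E$, and by $\widehat E$ the closed span of the spaces $P_jE$. Note that $\bZ$ maps $E\otimes\C^N$ into $\widehat E\otimes\C^N$.

\begin{lemma}\label{positive}
Let $\omega\geq0$ be of trace class, with support $E$. Let $\mathcal C'$ be a compact set of positive trace-class operators such that $\Tr(\omega'\Pi_{\widehat E})>0$ for all $\omega'\in\mathcal C'$. There exist $m$ and $c>0$ such that $\langle\omega',\tilde\omega\rangle_m\geq c$ whenever $\omega'\in\mathcal C'$, $\tilde\omega\geq0$ and $\|\tilde\omega-\omega\|_1\leq c$.
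\end{lemma}

\begin{proof}
The support of $\sum_jP_j\omega P_j$ is $\widehat E$. The open sets $\{\omega':\langle\omega',\omega\rangle_m>0\}$ increase with $m$ and therefore cover $\mathcal C'$. We conclude by compactness and by the bound $|\langle\omega',\omega''\rangle_m|\leq\|\omega'\|_1\|\omega''\|_1$.
\end{proof}

\subsection{Irreducible pieces}

Assume that $f(0)$ is invertible, and replace $\sB$ by $-f(0)^{-1}\sB$. For a closed subspace $E\subset\K$, define the functions of $Z$
$$\Gamma_E=(1-\Pi_E\sD\bZ)^{-1}\Pi_E\sC,\qquad U_E=(1-\bZ\Pi_E\sD)^{-1},\qquad g_E=1-\sB\bZ\Gamma_E.$$
They are bounded on $\Ba_\theta$, and $f(X)=f(0)g_\K(Z)$. The vector $v=\Gamma_Ey$ is the solution of
\begin{equation}\label{state}
v=\Pi_E(\sD\bZ v+\sC y).
\end{equation}
Denoting by $\partial_\xi$ the derivative in the direction $\xi$, we have
\begin{equation}\label{deriv}
\begin{gathered}
\bZ\Gamma_E=U_E\bZ\Pi_E\sC,\qquad\partial_\xi(\bZ\Gamma_E)=U_E\bx\Gamma_E,\\
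\partial_\xi^2(\bZ\Gamma_E)=2U_E\bx\Pi_E\sD U_E\bx\Gamma_E.
\end{gathered}
\end{equation}
Set $\sS=\sD+\sC\sB$. A closed subspace $H$ is called \emph{irreducible} if $0$ and $H$ are the only closed subspaces of $H$ which are invariant under all the operators $\Pi_H\sS P_j$.

\begin{proposition}\label{chain}
There exist finitely many irreducible subspaces $H_i$, an integer $l\geq1$ and $c>0$ such that, for all $X\in\Ba_R$ and $0<t<c$,
$$\nu\big(f(X),ct^l\big)\leq\sum_i\nu\big(g_{H_i}(Z),t\big).$$
\end{proposition}

\begin{proof}
We first build a finite chain of invariant subspaces, and then compare singular values along it.

\subsubsection*{Step 1}
Choose $\gamma>0$ so small that $\|\Pi_H\sC\|_2^2\leq\gamma$ implies $\|1-g_H\|\leq1/2$ on $\Ba_\theta$. Call such a subspace $H$ negligible.

By Zorn's lemma, there is a maximal chain of closed subspaces of $\K$ invariant under all the $\sS P_j$. It contains $0$ and $\K$, and it is stable under intersections and closed unions. For $\V$ in the chain, set $w(\V)=\|\Pi_\V\sC\|_2^2$. For each of the finitely many multiples $a$ of $\gamma$ in $(0,w(\K))$, let $\V_a^-$ be the closed union of the members with $w\leq a$, and $\V_a^+$ the intersection of the members with $w>a$. Monotone nets of projections converge strongly, so
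$$w(\V_a^-)\leq a\leq w(\V_a^+).$$
No member lies strictly between $\V_a^-$ and $\V_a^+$. By maximality, $\V_a^+\ominus\V_a^-$ is irreducible.

List $0$, $\K$ and the spaces $\V_a^\pm$ in increasing order as $\V_0\subset\cdots\subset\V_l$, and set $H_i=\V_i\ominus\V_{i-1}$. If $H_i$ is not negligible, some multiple $a$ lies strictly between $w(\V_{i-1})$ and $w(\V_i)$. This forces $\V_{i-1}=\V_a^-$ and $\V_i=\V_a^+$. Thus each $H_i$ is negligible or irreducible.

\subsubsection*{Step 2}
By the min-max principle,
\begin{equation}\label{product}
\nu(T_1T_2,t_1t_2)\leq\nu(T_1,t_1)+\nu(T_2,t_2).
\end{equation}
Let $L_E=1-\Pi_E\sS\bZ$, acting on $E\otimes\C^N$. The two Schur complements of
$$\begin{pmatrix}1-\Pi_E\sD\bZ&-\Pi_E\sC\\-\sB\bZ&1\end{pmatrix}$$
are $L_E$ and $g_E$, and the diagonal blocks have uniformly bounded inverses. For small $t$, we deduce that $\nu(g_E,ct)\leq\nu(L_E,t)$ and $\nu(L_E,ct)\leq\nu(g_E,t)$.

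The operator $L_\K$ is block triangular, with diagonal blocks $L_{H_1},\ldots,L_{H_l}$. It is therefore a product of the operators $L_{H_i}\oplus1$ and of unipotent operators with uniformly bounded inverses. By~\eqref{product}, $\nu(L_\K,ct^l)\leq\sum_i\nu(L_{H_i},t)$ for $t<1$. Finally, a negligible $H_i$ satisfies $\nu(g_{H_i},t)=0$ for $t<1/2$ and can be discarded.
\end{proof}

\section{Small singular values}\label{small}

This section proves Theorem~\ref{wegner}. The only probabilistic tool is Lemma~\ref{transport}. We use it first for a single vector, and then for the whole matrix.

\subsection{Regular sequences}

We identify $\He_N^m$ with the tuples whose coordinates of index $j>m$ vanish.

\begin{definition}\label{regular}
A sequence of random self-adjoint tuples $X=X^{(N)}$ is regular if, for all $m\in J$ and $\kappa>0$, there exists $K$ such that the following holds for all $N$. Conditionally on $(X_j)_{j>m}$, the tuple $(X_1,\ldots,X_m)$ has a density $\rho$ on $\He_N^m$, and, on an event of probability at least $1-\kappa$,
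\begin{equation}\label{harnack}
\rho(X+\xi)\geq e^{-K(1+N\|\xi\|_1)}\rho(X)\qquad\text{for all }\xi\in\He_N^m\text{ with }\|\xi\|\leq1/K.
\end{equation}
\end{definition}

Fix a regular sequence with $\Pb(X\in\Ba_R)\to1$, and fix $\kappa>0$. For each $m$, take the event given by the definition with $2^{-m}\kappa$ in place of $\kappa$. Let $\Omega=\Omega_N$ be the intersection of all these events with $\{X\in\Ba_R\}$. Then $\liminf\Pb(\Omega)\geq1-\kappa$.

Let us pass to the coordinates $Z$. On $\{\|Z_j\|<1,\ j\leq m\}$, the pull-back of $\rho$ by $\psi$ is
$$\tilde\rho(Z)=\rho(\psi(Z))\prod_{j\leq m}\prod_{a,b=1}^N\psi^{[1]}\big(\lambda_a(Z_j),\lambda_b(Z_j)\big),$$
where $\psi^{[1]}$ is the divided difference of $\psi$ and the $\lambda_a$ are the ordered eigenvalues. Its integral is at most $1$.

The function $\log\psi^{[1]}$ is Lipschitz on $[-1,1]^2$, and Lidskii's inequality gives $\sum_a|\lambda_a(Z_j+\xi_j)-\lambda_a(Z_j)|\leq\|\xi_j\|_1$. Moreover, the power series of $\psi$ shows that it is Lipschitz on contractions, both for $\|\cdot\|$ and for $\|\cdot\|_1$. Consequently, on $\Omega$, the inequality~\eqref{harnack} holds for $\tilde\rho$ and $Z$, with a larger constant $K$ depending on $m$.

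\subsection{A change of variables}

Fix $m\in J$, a closed subspace $E\subset\K$, and a function of the form
\begin{equation}\label{form}
G(Z)=\mathsf G_0+\sM\bZ\Gamma_E(Z),
\end{equation}
where $\mathsf G_0:\C^n\to\C^{n'}$ and $\sM:\K\to\C^{n'}$ are bounded. Let $I:\C^k\to\C^n\otimes\C^N$ be a deterministic isometry and let $t>0$. The function
$$\Phi(A)=\Tr(A^*A+t^2)^{1/2}$$
is smooth. It is also convex, being the trace norm of the matrix obtained by stacking $A$ and $t\cdot1$. We denote by $\mathcal H(Z)$ the positive operator on $\He_N^m$ whose quadratic form is
$$\xi\longmapsto\Phi''(GI)\big[\partial_\xi G\,I,\ \partial_\xi G\,I\big].$$

\begin{lemma}\label{transport}
There exists $C$, independent of $N$, $k$, $I$ and $t$, such that for $0<\lambda\leq1/(Ck)$,
$$\E\big[\mathbf 1_\Omega\det(1+\lambda\mathcal H)\big]\leq Ce^{C\lambda Nk}.$$
\end{lemma}

\begin{proof}
We condition on $(X_j)_{j>m}$, and we consider $\Psi(Z)=\Phi(G(Z)I)$ on the convex set $\{\|Z_j\|\leq\theta,\ j\leq m\}$. The gradient $A(A^*A+t^2)^{-1/2}$ of $\Phi$ is a contraction with $k$ columns. By~\eqref{deriv}, $|\partial_\xi\Psi|\leq Ck\|\xi\|$, so that
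$$\|\nabla\Psi\|\leq\|\nabla\Psi\|_1\leq Ck.$$

The Hessian of $\Psi$ is $\mathcal H+\mathcal H'$, where $\mathcal H'$ comes from the second derivative of $G$. By~\eqref{deriv}, the quadratic form of $\mathcal H'$ is a sum of $k$ terms $\operatorname{Re}\langle\bx p,T\bx q\rangle$, with $\|p\|,\|q\|,\|T\|\leq C$. The map $\xi\mapsto\bx q$, defined on $(\He_N^m,\|\cdot\|_2)$, has operator norm at most $\|q\|$. Its Hilbert--Schmidt norm is at most $\sqrt N\|q\|$, because the squares of the elements of an orthonormal basis of $\He_N$ add up to $N\cdot1$. Hence $\mathcal H'$ has operator norm at most $Ck$ and trace norm at most $CNk$.

Take $\lambda k$ so small that $\lambda\|\mathcal H'\|\leq1/2$ and $\lambda\|\nabla\Psi\|\leq1/K$. The map $Z\mapsto Z+\lambda\nabla\Psi(Z)$ is the gradient of a strictly convex function, so it is injective. Therefore
$$\int\tilde\rho(Z+\lambda\nabla\Psi)\det(1+\lambda\mathcal H+\lambda\mathcal H')\diff Z\leq1.$$
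On $\Omega$, we have $\tilde\rho(Z+\lambda\nabla\Psi)\geq e^{-K(1+C\lambda Nk)}\tilde\rho(Z)$. Finally, $\det(A+B)\geq\det A\det(1+B)$ whenever $0<A\leq1$ and $B\geq0$. Thus
$$\det(1+\lambda\mathcal H+\lambda\mathcal H')\geq\det(1-\lambda|\mathcal H'|)\det(1+\lambda\mathcal H)\geq e^{-C\lambda Nk}\det(1+\lambda\mathcal H),$$
and the lemma follows.
\end{proof}

We need two lower bounds on $\Phi''$. If $k=1$ and $\|A\|\leq t$, direct differentiation gives
\begin{equation}\label{hess1}
\Phi''(A)[\Delta,\Delta]\geq\frac{t^2\|\Delta\|^2}{(\|A\|^2+t^2)^{3/2}}\geq\frac{\|\Delta\|^2}{3t}.
\end{equation}
If $A$ is square, and $u_a$, $y_a$ are its left and right singular vectors for the singular values in $[0,t]$, then
\begin{equation}\label{hess2}
\Phi''(A)[\Delta,\Delta]\geq\frac1{3t}\sum_{a,b}|\langle u_a,\Delta y_b\rangle|^2.
\end{equation}
To see this, write $\Phi(A)=\frac12\Tr\varphi(\tilde A)$, with $\varphi(x)=(x^2+t^2)^{1/2}$ and $\tilde A=\left(\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right)$. In an eigenbasis of $\tilde A$, the second derivative is $\frac12\sum_{a,b}(\varphi')^{[1]}(\lambda_a,\lambda_b)|\tilde\Delta_{ab}|^2$. All the terms are non-negative, and $\varphi''\geq1/(3t)$ on $[-t,t]$.

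\subsection{The support of almost null vectors}

The next proposition is the main step, and the only place where irreducibility is used.

\begin{proposition}\label{support}
Let $H$ be irreducible, and let $\omega\geq0$ be a trace-class operator whose support $E$ satisfies $0\neq E\subsetneq H$. There exists $\delta>0$ such that, for large $N$, the following event has probability at most $e^{-N}$: $\Omega$ occurs, and there is a unit vector $y\in\C^n\otimes\C^N$ with
\begin{equation}\label{bad}
\|g_H(Z)y\|\leq\delta\qquad\text{and}\qquad\|\omega(\Gamma_H(Z)y)-\omega\|_1\leq\delta^2.
\end{equation}
\end{proposition}

\begin{proof}
In the first step, we derive from~\eqref{bad} a system of $rN$ complex equations in $(r-1)N$ unknowns. In the second, we show that the noise moves almost all of these equations. The third step is a union bound. No constant below depends on $\delta$.

\subsubsection*{Step 1}
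Since $H$ is irreducible, there is a unit vector $\phi\in H\ominus E$ such that $\phi^*\sS P_j$ does not vanish on $E$ for some $j$. In other words, $\phi^*\sS$ does not vanish on $\widehat E$. Define
$$\sM=\begin{pmatrix}\sB\\\phi^*\sS\end{pmatrix}\Pi_{\widehat E}:\K\to\C^n\oplus\C.$$
Let $\Y$ be the range of $\sM$, and $r$ its dimension. The last coordinate does not vanish on $\Y$, so
$$\Y_0=\{y\in\C^n:(y,0)\in\Y\}$$
has dimension $r-1$. We will use the following function of the form~\eqref{form}:
$$G(Z)y=\sM\bZ\Gamma_E(Z)y-(y,0).$$

Let $y$ satisfy~\eqref{bad} and set $v=\Gamma_Hy$. We have
$$\|(1-\Pi_E)v\|^2=\Tr\big((1-\Pi_E)\omega(v)\big)\leq\delta^2.$$
Applying $\Pi_E$ to the equation~\eqref{state} for $H$, we obtain
$$v-\Gamma_Ey=(1-\Pi_E\sD\bZ)^{-1}(1-\Pi_E)v=O(\delta).$$
Moreover, $\sB\bZ v=y-g_Hy=y+O(\delta)$. Applying $\phi^*$ to the same equation gives
$$\phi^*\sS\bZ v=\phi^*(\sD\bZ v+\sC y)+O(\delta)=\phi^*v+O(\delta)=O(\delta).$$
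Since $\bZ\Gamma_Ey\in\widehat E\otimes\C^N$, these estimates yield $G(Z)y=O(\delta)$.

In particular, $(y,0)$ is within $O(\delta)$ of $\Y\otimes\C^N$. The fixed linear map $y\mapsto(1-\Pi_\Y)(y,0)$ on $\C^n$ has kernel $\Y_0$, so $y$ is within $O(\delta)$ of $\Y_0\otimes\C^N$. If $r=1$, this is impossible for small $\delta$ and we are done. Otherwise, let $\mathcal N$ be a $\delta$-net of the unit sphere of $\Y_0\otimes\C^N$, with $|\mathcal N|\leq(3/\delta)^{2(r-1)N}$. The event~\eqref{bad} implies that, for some $y\in\mathcal N$,
\begin{equation}\label{net}
\|G(Z)y\|\leq C_1\delta\qquad\text{and}\qquad\|\omega(\Gamma_E(Z)y)-\omega\|_1\leq C_1\delta.
\end{equation}

\subsubsection*{Step 2}
Assume~\eqref{net}, and now set $v=\Gamma_Ey$. Consider the real-linear map
$$T:\He_N^m\to\Y\otimes\C^N,\qquad T\xi=\partial_\xi G\,y=\sM U_E\bx v.$$
We claim that there are $m$, $\ell$ and $c_0>0$, independent of $N$, $Z$ and $y$, such that for small $\delta$ the map $T$ has at least $2rN-2\ell^2$ singular values which are at least $c_0/2$.

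For a unit vector $q\in\Y\otimes\C^N$, set $p=U_E^*\sM^*q$. By Lemma~\ref{tight}, the vectors $p$ form a tight set, and so do the vectors $v$. Both $U_E$ and $U_E^{-1}$ preserve $\widehat E\otimes\C^N$. Hence $\sM U_E$ maps this space onto $\Y\otimes\C^N$ with a uniformly bounded right inverse, which gives $\|\Pi_{\widehat E}p\|\geq c$. Lemma~\ref{positive} then provides $m$ and $c_0$ such that, for small $\delta$,
$$\langle\omega(p),\omega(v)\rangle_m\geq c_0^2.$$

Define $\Theta\in M_N(\C)^m$ by $\langle p,\bx v\rangle=\sum_j\Tr(\Theta_j\xi_j)$. By~\eqref{pairing}, $\|\Theta\|_2\geq c_0$. The vector $T^*q$ is the self-adjoint part $\operatorname{Re}\Theta$, which we must bound from below.

Given $\eta>0$, tightness provides a projection $Q$ on $\K$, of finite rank $\ell$, such that $\|v-Qv\|\leq\eta$ and $\|p-Qp\|\leq\eta$ for all our vectors. We have $Qv\in\K\otimes V$ for some subspace $V\subset\C^N$ of dimension at most $\ell$. Restrict $q$ by the condition $(Q\otimes\Pi_V)p=0$, which defines a subspace of complex codimension at most $\ell^2$.

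Let $\Theta'$ be defined as $\Theta$, with $Qp$ and $Qv$ in place of $p$ and $v$. Then $\|\Theta-\Theta'\|_2\leq C\eta$, and $\Theta'_j=\Pi_V\Theta'_j(1-\Pi_V)$. The last identity implies that $\|\operatorname{Re}\Theta'\|_2=\|\Theta'\|_2/\sqrt2$. If $\eta$ is small enough, we obtain $\|T^*q\|_2\geq c_0/2$ for all unit vectors $q$ of the subspace. This proves the claim.

\subsubsection*{Step 3}
Fix $y\in\mathcal N$. Apply Lemma~\ref{transport} with $k=1$, $I=y$, $t=C_1\delta$, and $\lambda$ a small constant. On the event~\eqref{net}, Step~2 and~\eqref{hess1} give
$$\det(1+\lambda\mathcal H)\geq(c/\delta)^{2rN-2\ell^2}.$$
By Markov's inequality and a union bound over $\mathcal N$, the probability to be estimated is at most
$$(3/\delta)^{2(r-1)N}\,C^N\,(\delta/c)^{2rN-2\ell^2}\leq C_2^N\delta^{2N-2\ell^2}.$$
This is at most $e^{-N}$ if $\delta$ is small and $N\geq2\ell^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{wegner}}

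We will show that for each irreducible $H$ there are events $\Omega'\subset\Omega$ with $\Pb(\Omega\setminus\Omega')\leq Ce^{-N}$ and
\begin{equation}\label{irred}
\E\big[\mathbf 1_{\Omega'}\,\nu(g_H(Z),t)^2\big]\leq CN^2t\qquad\text{for all }t>0.
\end{equation}
By Proposition~\ref{chain}, the theorem follows with $\alpha=1/l$. Since $\nu\leq nN$, only small values of $t$ need to be considered.

\subsubsection*{Step 1}
Let $y$ and $u$ be unit vectors with $\|g_Hy\|\leq1/2$ and $\|g_H^*u\|\leq1/2$. Set $v=\Gamma_Hy$ and $p=U_H^*\sB^*u$. By the definition of $g_H$ and by~\eqref{deriv},
$$\sB\bZ v=y-g_Hy,\qquad\sC^*\Pi_H\bZ\Pi_{\widehat H}\,p=u-g_H^*u.$$
Thus $\|v\|\geq c$ and $\|\Pi_{\widehat H}p\|\geq c$. Let $\mathcal C$ and $\mathcal C'$ be the closures of the sets of all the operators $\omega(v)$ and $\omega(p)$ obtained in this way, for all $N$ and $Z$. They are compact by Lemma~\ref{tight}. The elements of $\mathcal C$ are non-zero and supported in $H$, and $\Tr(\omega'\Pi_{\widehat H})\geq c^2$ on $\mathcal C'$.

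Each $\omega\in\mathcal C$ with support $H$ has a neighbourhood given by Lemma~\ref{positive}. Each other $\omega\in\mathcal C$ has a neighbourhood given by Proposition~\ref{support}. Finitely many of these neighbourhoods cover $\mathcal C$. We define $\Omega'$ by removing from $\Omega$ the corresponding events~\eqref{bad}. There are then $t_0\in(0,1/2)$, $m$ and $c>0$ such that, on $\Omega'$,
\begin{equation}\label{transversal}
\langle\omega(p),\omega(v)\rangle_m\geq c\qquad\text{whenever }\|g_Hy\|\leq t_0\text{ and }\|g_H^*u\|\leq t_0.
\end{equation}

\subsubsection*{Step 2}
Let $t\leq t_0$. Apply Lemma~\ref{transport} with this $m$, with $G=g_H$, $I$ the identity, $k=nN$ and $\lambda=c/N^2$. Since $\det(1+\lambda\mathcal H)\geq\lambda\Tr\mathcal H$, we obtain
$$\E[\mathbf 1_\Omega\Tr\mathcal H]\leq CN^2.$$
On the other hand, let $u_a,y_a$ be the singular vectors of $g_H(Z)$ for the singular values in $[0,t]$, and let $p^a,v^a$ be the associated vectors of Step~1. By~\eqref{deriv}, $\langle u_a,\partial_\xi g_H\,y_b\rangle=-\langle p^a,\bx v^b\rangle$. On $\Omega'$, it follows from~\eqref{hess2}, \eqref{pairing} and~\eqref{transversal} that
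$$\Tr\mathcal H\geq\frac1{3t}\sum_{a,b}\langle\omega(p^a),\omega(v^b)\rangle_m\geq\frac c{3t}\,\nu(g_H(Z),t)^2.$$
This proves~\eqref{irred}.\qed

\section{Random matrices}\label{matrices}

We now deduce Theorem~\ref{main} from Theorem~\ref{wegner}, and we apply it to the models of the introduction.

\subsection{Large-$N$ limit}

\begin{theorem}\label{det}
Let $X^{(N)}$ and $x$ be as in Theorem~\ref{main}. Let $f$ be analytic on $\Ba_R$ with values in $M_n(\C)$, and let $f(0)$ be invertible. Then $(\Tr\otimes\tau)(\mathbf 1_{[0,t]}(|f(x)|))\leq Ct^{\alpha/2}$ for all $t>0$, and, in probability,
$$\frac1N\log\big|\det f(X^{(N)})\big|\longrightarrow(\Tr\otimes\tau)\big(\log|f(x)|\big)>-\infty.$$
\end{theorem}

\begin{proof}
Since $f$ is a uniform limit of polynomials on $\Ba_R$, the empirical distribution of the singular values $\sigma_a$ of $f(X^{(N)})$ converges in probability to the distribution of $|f(x)|$. By Theorem~\ref{wegner} and the Cauchy--Schwarz inequality,
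$$\E\big[\mathbf 1_{\mathcal E_N}\,\nu(f(X^{(N)}),t)\big]\leq CNt^{\alpha/2}.$$
Taking $\kappa=1/2$ and letting $N\to\infty$ gives the first assertion. For arbitrary $\kappa$, we have
$$\E\Big[\mathbf 1_{\mathcal E_N}\frac1N\sum_a\log^+\frac t{\sigma_a}\Big]=\frac1N\int_0^t\E\big[\mathbf 1_{\mathcal E_N}\,\nu(f(X^{(N)}),t')\big]\frac{\diff t'}{t'}\leq Ct^{\alpha/2}.$$
Write $\log\sigma_a=\log\max(\sigma_a,t)-\log^+(t/\sigma_a)$. The second assertion follows by letting $N\to\infty$, then $t\to0$, and then $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{det} to $f=F-z$, for each $z\neq F(0)$. The logarithmic potential of $\mu_{F(X^{(N)})}$ converges in probability to that of $\mu_{F(x)}$ at all these points. On the event $\{X^{(N)}\in\Ba_R\}$, the measures are supported in a fixed disc, so their potentials are uniformly bounded in $L^2_{\mathrm{loc}}(\C)$. The potentials therefore converge in $L^1_{\mathrm{loc}}(\C)$, in probability. It remains to apply the distributional Laplacian.
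\end{proof}

\subsection{Gaussian and Gibbs ensembles}\label{gibbs}

Let $V$ be a self-adjoint polynomial, and suppose that $X^{(N)}$ has a density proportional to $e^{-N\Tr V(X)}$. If $\|X\|\leq R$ and $\|\xi\|\leq1$, then
$$|\Tr V(X+\xi)-\Tr V(X)|\leq C_R\|\xi\|_1.$$
The sequence is thus regular as soon as $\|X^{(N)}\|$ is tight. No convexity of $V$ is needed. In particular, a finite or countable family of independent non-zero real multiples of GUE matrices is regular. It converges in distribution to a free semicircular family~\cite{VDN}.

\subsection{Brownian motion on $GL_N(\C)$}

Let $\mathcal W$ be the matrix whose entries are independent complex Brownian motions with $\E|(\mathcal W_t)_{ab}|^2=t/N$. With the normalization of~\cite{Cebron}, $G^{(N)}$ solves $\diff G^{(N)}_t=\diff\mathcal W_t\,G_t^{(N)}$ and $G^{(N)}_0=1$. The following lemma is proved in the appendix.

\begin{lemma}\label{heat}
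For all $t>0$, the real and imaginary parts of $G_t^{(N)}$ form a regular sequence.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{brownian}, first item]
We may assume that $0=t_0<t_1<\cdots<t_k$. Let $X^{(N)}$ consist of the real and imaginary parts of the matrices $G^{(N)}_{t_i}(G^{(N)}_{t_{i-1}})^{-1}-1$. The increments are independent, so $X^{(N)}$ is regular by Lemma~\ref{heat}. It converges in distribution by~\cite{Cebron,Kemp}. By the strong convergence theorem of~\cite{BCC}, the norms of the increments and of their inverses are bounded by a constant with probability tending to one.

The real and imaginary parts of the $G^{(N)}_{t_i}$ are self-adjoint polynomials in $X^{(N)}$. An analytic function of them is thus an analytic function of $X^{(N)}$, and Theorem~\ref{main} applies.

Now let $F$ be a polynomial which also involves inverses. We can write $F=pf^{-1}q$, where $p$ is a row, $q$ a column and $f$ a square matrix of polynomials in $X$, and where $f$ is triangular with diagonal entries among $1$, $G_{t_i}$ and $G_{t_i}^*$. Indeed, this form is stable under sums, by taking direct sums, and under products, by using $\left(\begin{smallmatrix}f_1&-q_1p_2\\0&f_2\end{smallmatrix}\right)$. We have
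$$\det\begin{pmatrix}f&q\\p&z\end{pmatrix}=\det f\cdot\det(z-F),$$
and the same factorization holds for Fuglede--Kadison determinants. For $z\neq F(0)$, Theorem~\ref{det} applies to $f$ and to the matrix on the left. We conclude as in the proof of Theorem~\ref{main}.
\end{proof}

\subsection{Degenerate diffusions}

\begin{proof}[Proof of Theorem~\ref{brownian}, second item]
We use the L\'evy--Ciesielski expansion $W_t=\sum_{j\geq1}\phi_j(t)A_j$. The $A_j$ are independent GUE matrices, and the $\phi_j$ are the $\mathbb R^d$-valued Schauder functions, listed generation by generation. The series $\sum_jj^{1/4}|\phi_j(t)|$ converges uniformly on $[0,T]$. Set $X_j=j^{-1/4}A_j$. This sequence is regular by Section~\ref{gibbs}. By Gaussian concentration,
$$\Pb(\|X\|>3)\leq\sum_jCe^{-cN\sqrt j}\longrightarrow0.$$

To any bounded complex tuple $X$, associate the path $w_t(X)=\sum_jj^{1/4}\phi_j(t)X_j$, and let $Y_t(X)$ solve~\eqref{sde} with this path in place of $W$. Since the equation is non-explosive, $Y_t(X)$ is uniformly bounded for $X\in\Ba_4$. The drift is Lipschitz on a tube around a large ball. By Gronwall's lemma, if $\|\operatorname{Re}X\|\leq4$ and $\|\operatorname{Im}X\|$ is small enough, then $Y_t(X)$ exists on $[0,T]$ and
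$$\|Y_t(X)-Y_t(\operatorname{Re}X)\|\leq C\|\operatorname{Im}X\|.$$
The same lemma shows that $Y_t(X)$ is continuous for coordinatewise convergence, and that it is the uniform limit of its Euler schemes. These schemes satisfy condition~(2) of Definition~\ref{analytic}, hence so does $Y_t$.

Consequently, for $F$ analytic, $X\mapsto F(Y_{t_1}(X),\ldots,Y_{t_k}(X))$ is analytic on $\Ba_3$, and Theorem~\ref{main} applies. At the limit $x$, the path $w_t(x)$ is a free Brownian motion. Passing to the limit in the Euler schemes shows that $Y_t(x)$ solves~\eqref{sde} driven by it.
\end{proof}

\section{A smooth counterexample}\label{counter}

This last section proves Theorem~\ref{smooth}. We build a sequence of smooth functions which divides a subspace in two at each stage. In $M_N(\C)$ the process stops after $\log_2N$ stages, whereas in the free limit it never stops.

\subsection{Smooth functions}

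Let $\|F\|_{i,R}$ be the supremum of $\|\partial_{\xi_1}\cdots\partial_{\xi_i}F(X)\|$ over all $X\in\Ba_R$ and all self-adjoint directions of norm at most $1$. The smooth functions are the closure of the polynomials for these seminorms, where $i\geq0$ and $R>0$.

Fix $l$ and $R$, and set $[F]=1+\max_{1\leq i\leq l}\|F\|_{i,R}^{1/i}$. We use two estimates.
\begin{enumerate}
\item If $F$ and $F'$ are bounded by $K\geq1$, the Leibniz rule gives $[FF']\leq K^2([F]+[F'])$.
\item If $h$ is smooth and self-adjoint, Duhamel's formula gives $\|e^{\mathrm ith}\|_{i,R}\leq C(1+|t|)^i[h]^i$ for $i\leq l$. Let $\varphi\in C^\infty(\mathbb R)$ be supported in a fixed interval. By Fourier inversion, $\varphi(h)$ is smooth and $\|\varphi(h)\|_{i,R}\leq C\|\varphi\|_{C^{i+2}}[h]^i$.
\end{enumerate}

\subsection{Construction}

Let $\zeta>0$ be a zero of the Fourier transform of the semicircle law, and set $u=e^{\mathrm i\zeta X_1}e^{\mathrm i\zeta X_2}$. Choose a real function $\chi\in C_c^\infty(\mathbb R)$ with $|\chi|\leq1$ and $\chi(x)=x/3$ on $[-2,2]$. Set
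$$x_k=u^k\chi(X_3)u^{-k},\qquad k\geq1.$$
These are smooth self-adjoint contractions, with $[x_k]\leq Ck$. At the semicircular triple $s$, the unitary $u$ is a product of two free centred unitaries, so it is a Haar unitary free from $s_3$. The $x_k(s)$ are therefore free semicircular variables of variance $1/9$.

For $0<\delta<1$, let $\varphi_\delta:\mathbb R\to[0,1]$ be smooth, supported in $[\delta/2,2]$, equal to $1$ on $[\delta,1]$, and such that $\|\varphi_\delta\|_{C^i}\leq C_i\delta^{-i}$. Let $\delta_k=c_14^{-k}$, where $c_1$ is a small constant chosen below, and let $\gamma_k(\lambda)=\lambda^{-1/2}\varphi_{\delta_k^2/2}(\lambda)$. Starting from $e_0=1$, define the contractions
\begin{align*}
h_k&=e_{k-1}x_{2k-1}e_{k-1},&b_k&=\varphi_{\delta_k}(h_k)\,x_{2k}\,\varphi_{\delta_k}(-h_k),\\
a_k&=b_k\,\gamma_k(b_k^*b_k),&e_k&=\varphi_{\delta_k^2}(b_k^*b_k).
\end{align*}
The two estimates above give $[a_k]+[e_k]\leq C^k([e_{k-1}]+k)$, and hence $[a_k]\leq e^{Ck^2}$. With $\varepsilon_k=e^{-k^3}$, the series
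$$F_k=\sum_{j\geq k}\varepsilon_j\,a_k\cdots a_{j-1}a_j^*=\varepsilon_ka_k^*+a_kF_{k+1}$$
converges for every seminorm. We will show that the smooth function $F=e^{26}F_1$ has the required properties.

\subsection{Proof of Theorem~\ref{smooth}}

\subsubsection*{Step 1}
Evaluate these functions at a self-adjoint triple of matrices, or at $s$. Let $E_k$ be the support projection of $e_k$. By construction,
$$a_k=\mathbf 1_{\{h_k>0\}}\,a_k\,\mathbf 1_{\{h_k<0\}},\qquad\mathbf 1_{\{h_k\neq0\}}\leq E_{k-1},\qquad a_k^*a_kE_k=E_k.$$
Thus $a_k^2=0$ and $E_ka_k=0$. Moreover, $a_kE_k$ is a partial isometry, and $E_k$ and $a_kE_ka_k^*$ are orthogonal equivalent subprojections of $E_{k-1}$. Since $F_{k+1}=E_kF_{k+1}E_k$, we obtain
$$F_k^2=\varepsilon_k\big(F_{k+1}+a_kF_{k+1}a_k^*\big),\qquad F_k^*F_k\geq\varepsilon_k^2\,a_kE_ka_k^*.$$
The first identity says that $F_k^2$ is $\varepsilon_k$ times the orthogonal sum of two copies of $F_{k+1}$. By induction,
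\begin{equation}\label{power}
F_1^{2^k}=\pi_k\times\big(\text{an orthogonal sum of $2^k$ copies of }F_{k+1}\big),\qquad\pi_k=\prod_{j\leq k}\varepsilon_j^{2^{k-j}}.
\end{equation}
For matrices of size $N$, the rank of $E_k$ is at most $2^{-k}N$. Hence $F_{k+1}=0$ as soon as $2^k>N$, and $F_1$ is nilpotent.

\subsubsection*{Step 2}
We now evaluate at $s$. Let $p_k=\mathbf 1_{\{1\}}(e_k)\leq E_k$. We claim that
\begin{equation}\label{half}
\tau(p_k)\geq\tau(p_{k-1})/2-C\delta_k,
\end{equation}
with an absolute constant $C$.

We use two standard facts on compressions of a semicircular variable $x$ of variance $1/9$ by projections free from it~\cite{VDN}. If $\tau(p)=t$, then $pxp$ is semicircular of variance $t/9$ in $(p\mathcal Ap,\tau/t)$. If $q_+$ and $q_-$ are orthogonal and both have trace $t$, then $|q_+xq_-|$ is quarter-circular with second moment $t/9$ in $(q_-\mathcal Aq_-,\tau/t)$. Both densities are bounded by $C/\sqrt t$.

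We have $p_{k-1}h_kp_{k-1}=p_{k-1}x_{2k-1}p_{k-1}$. By the first fact and the min-max principle, each of the projections $\mathbf 1_{[\delta_k,1]}(\pm h_k)$ has trace at least $t=\tau(p_{k-1})/2-C\delta_k$. We may assume that $t>0$. Choose subprojections $q_\pm$ of trace $t$ in the diffuse algebra $W^*(x_1,\ldots,x_{2k-1})$. Then $q_+b_kq_-=q_+x_{2k}q_-$. By the second fact and the min-max principle, $\mathbf 1_{[\delta_k,1]}(|b_k|)$ has trace at least $t-C\delta_k$. This projection is dominated by $p_k$, which proves~\eqref{half}.

If $c_1$ is small enough, iterating~\eqref{half} gives $2^k\tau(E_k)\geq1/2$ for all $k$.

\subsubsection*{Step 3}
By~\eqref{power} and the lower bound on $F_{k+1}^*F_{k+1}$, the distribution of $|F_1(s)^{2^k}|$ gives mass at least $2^k\tau(E_{k+1})\geq1/4$ to $[\pi_k\varepsilon_{k+1},\infty)$. Moreover,
$$(\pi_k\varepsilon_{k+1})^{2^{-k}}\longrightarrow\exp\Big(-\sum_{j\geq1}j^32^{-j}\Big)=e^{-26}.$$
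By Haagerup and Schultz~\cite[Theorem 8.1]{HS}, for any element $a$ of a $\mathrm{II}_1$ factor, the distribution of $|a^n|^{1/n}$ converges weakly to the law of $|z|$ under $\mu_a$. Therefore $\mu_{F_1(s)}(\{|z|\geq e^{-26}\})\geq1/4$.\qed

\section*{Appendix. Regularity of the heat kernel on $GL_N(\C)$}

We prove Lemma~\ref{heat}, writing $G$ for $G^{(N)}$. We first bound some operator norms, and then apply Girsanov's theorem.

\subsection*{Norm bounds}

Let $a_s,b_s$ be adapted processes with $\|a_s\|\|b_s\|\leq K$. The maps $\Lambda_s:\xi\mapsto a_s\xi b_s/K$ are contractions for $\|\cdot\|_2$. If $\mathcal W'$ is an independent copy of $\mathcal W$, then by L\'evy's characterization the process
$$\int_0^{\cdot}\Lambda_s\diff\mathcal W_s+\int_0^{\cdot}(1-\Lambda_s\Lambda_s^*)^{1/2}\diff\mathcal W'_s$$
has the law of $\mathcal W$. Its conditional expectation given $\mathcal W$ is the first integral. The inequalities of Jensen and Doob give
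$$\E\sup_{t'\leq t}\Big\|\int_0^{t'}a_s\diff\mathcal W_s\,b_s\Big\|^2\leq4K^2\,\E\|\mathcal W_t\|^2\leq CK^2t.$$

Apply this bound to $G-1=\int\diff\mathcal W\,G$, stopped when $\|G-1\|$ reaches $1/2$. This stopping time exceeds some $t_0>0$, independent of $N$, with probability at least $1/2$. We restart the process at this time, and so on. By the strong Markov property, the number $k$ of restarts before time $t$ is tight, uniformly in $N$. On $[0,t]$, the norms of $G$ and $G^{-1}$ are at most $2^{k+1}$.

By the same bound and a stopping argument, the norm of
$$M=\int_0^tG_s^*\diff\mathcal W_s\,(G_s^*)^{-1}$$
is tight as well. Given $\kappa>0$, we can thus choose $K$ such that, for all $N$, the event
$$\mathcal G=\Big\{\|M\|<K,\ \sup_{s\leq t}\|G_s^{\pm1}\|<K\Big\}$$
has probability at least $1-\kappa/2$.

\subsection*{Quasi-invariance}

Let $\zeta\in M_N(\C)$ with $\|\zeta\|\leq1$. The process $G_se^{s\zeta/t}$ solves the equation of $G$ with $\diff\mathcal W_s$ replaced by $\diff\mathcal W_s+\beta_s\diff s$, where $\beta_s=G_s\zeta G_s^{-1}/t$. We switch off this drift when $\|G_s\|$ or $\|G_s^{-1}\|$ reaches $K$, so that Girsanov's theorem applies. On $\mathcal G$, the Girsanov density equals
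$$\exp\Big(-\frac{2N}t\operatorname{Re}\Tr(\zeta^*M)-N\int_0^t\|\beta_s\|_2^2\diff s\Big)\geq e^{-CN\|\zeta\|_1}.$$
For every Borel set $A$, we deduce that
$$\Pb(G_t\in Ae^\zeta)\geq e^{-CN\|\zeta\|_1}\,\Pb(\mathcal G\cap\{G_t\in A\}).$$

Let $\rho$ be the Lebesgue density of $G_t$, which is continuous on $GL_N(\C)$. Let $\rho_0\leq\rho$ be the density of the measure $\Pb(\mathcal G\cap\{G_t\in\cdot\})$. The Jacobian of $g\mapsto ge^\zeta$ is $e^{2N\operatorname{Re}\Tr\zeta}$. Thus, for almost every $g$,
$$\rho(ge^\zeta)\geq e^{-CN\|\zeta\|_1}\rho_0(g).$$
By continuity of $\rho$, the exceptional set can be chosen independently of $\zeta$.

We have $\Pb(\rho_0(G_t)<\rho(G_t)/2)\leq2\int(\rho-\rho_0)\leq\kappa$. Outside this event, $\rho_0(G_t)>0$ and hence $\|G_t^{-1}\|\leq K$, almost surely. For $\|\xi\|\leq1/(2K)$, we then write $G_t+\xi=G_te^\zeta$ with $\zeta=\log(1+G_t^{-1}\xi)$. Since $\|\zeta\|\leq1$ and $\|\zeta\|_1\leq2K\|\xi\|_1$, we obtain
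$$\rho(G_t+\xi)\geq\tfrac12e^{-CN\|\xi\|_1}\rho(G_t).$$
This is~\eqref{harnack} for the pair of real and imaginary parts. It holds also for the conditional density of the real part, which is proportional to $\rho$.\qed

\end{document}
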